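\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\ord}{ord}

\title{A subexponential bound for the $S$-unit equation\\ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S$ be a set of $s$ places of a function field in one variable. How many non-constant functions $u$ are there such that both $u$ and $1-u$ have all their zeros and poles in $S$? The known upper bounds, from Evertse's in 1986 to the bound $9^{s-1}$ of Zannier and Evertse--Zannier, are exponential in $s$, even for the field $\mathbb{C}(X)$. Over the rational numbers, Erd\H{o}s, Stewart and Tijdeman conjectured that the true growth is subexponential.

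We prove that it is subexponential in every function field of characteristic zero. In genus $\gamma$, the number of solutions is at most $\exp(O((\gamma+1)^{1/4}s^{3/4}\log^3 s))$. The bound also holds for separable solutions in characteristic greater than $9s$, where there can be $\exp(\Omega(\sqrt s))$ of them. The proof treats the equation as a list recovery problem. We build a lattice of differential polynomials, resembling one in the list recovery algorithm of Goyal, Harsha, Kumar and Shankar, using the hidden derivatives of Brakensiek, Chen, Putterman, Zhang and Zheng. A short vector of this lattice gives one differential equation that holds for all solutions of large degree.
\end{abstract}

\section{Introduction}

Let $\F$ be an algebraically closed field, $\cC$ a smooth projective curve of genus $\gamma$ over $\F$, and $K$ its function field. The case to keep in mind is $K=\F(X)$, where $\gamma=0$. For a set $S$ of $s$ points of $\cC$, an \emph{$S$-unit} is a non-zero function whose zeros and poles all lie in $S$. The \emph{$S$-unit equation} asks for two $S$-units that sum to $1$. We write
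\[
\cU(S)=\{u\in K : du\neq 0,\text{ and } u \text{ and } 1-u \text{ are $S$-units}\}
\]
and call the elements of $\cU(S)$ \emph{solutions}. In characteristic zero, the condition $du\ne0$ only excludes constants. In characteristic $p$ it excludes $p$-th powers, since one solution would otherwise produce infinitely many. Many Diophantine problems reduce to this equation, and bounds on their numbers of solutions are inherited from it.

The basic quantitative question is how fast the number of solutions can grow with $s$. For the corresponding equation over $\mathbb{Q}$, Evertse \cite{Eve84} proved the upper bound $\exp(O(s))$. Erd\H{o}s, Stewart and Tijdeman \cite{EST88} constructed sets with $\exp(s^{1/2-o(1)})$ solutions, and Konyagin and Soundararajan \cite{KS07} raised the exponent to $2-\sqrt2$. The conjecture of \cite{EST88} is that the maximum is $\exp(s^{2/3+o(1)})$.

Over function fields one can differentiate, which gives the sharp degree bound of the Mason--Stothers theorem \cite{Mas84}. Nevertheless, the bounds on the \emph{number} of solutions have remained exponential. In characteristic zero, Evertse \cite{Eve86} obtained $2\cdot 7^{2s}$. Zannier \cite{Zan04} and Evertse and Zannier \cite{EZ08} obtained $3^r$ for solutions in a group of rank $r$ modulo constants, which gives $|\cU(S)|\le 9^{s-1}$. In positive characteristic, Koymans and Pagano \cite{KP17} proved a bound that is again exponential in the rank. To our knowledge, whether $|\cU(S)|\le \exp(o(s))$ was open even for $K=\mathbb{C}(X)$.

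Our approach comes from coding theory. In list recovery, each evaluation point carries a short list of allowed values, and one looks for the low degree functions that take an allowed value often. A solution of degree $h$ takes a value in the list $\{0,1,\infty\}$ at $3h$ points of $S$, counted with multiplicity. Goyal, Harsha, Kumar and Shankar \cite{GHKS25}, building on \cite{Ale05,GW13,GHKS24}, solve list recovery for multiplicity codes by capturing all the options at a point in one local lattice of differential polynomials. They then combine the local lattices and take a short vector. We phrase our interpolation step, a dimension count, in this lattice language. We obtain the following theorem.

\begin{theorem}[Main result]\label{thm:main}
There is an absolute constant $C$ for which the following holds. Let $s\ge2$ and $\gamma<s$, and let $\F$ have characteristic zero or greater than $9s$. Then every set $S$ of $s$ points on a curve of genus $\gamma$ over $\F$ satisfies
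\[
|\cU(S)|\le \exp\left(C\,(\gamma+1)^{1/4}\,s^{3/4}\log^3 s\right).
\]
\end{theorem}

\begin{remark}
The bound is $\exp(o(s))$ whenever $\gamma=o(s/\log^{12}s)$, and it is $\exp(s^{3/4+o(1)})$ for each fixed function field of characteristic zero. In characteristic zero the hypothesis $\gamma<s$ can be dropped, since the bound $9^{s-1}$ covers the remaining case.
\end{remark}

\begin{remark}
In the generality of Theorem~\ref{thm:main}, the exponent $3/4$ cannot be replaced by anything below $1/2$ (Proposition~\ref{prop:lower}). We do not reach the exponent $2/3$ suggested by \cite{EST88}, and we prove nothing about number fields or small characteristic.
\end{remark}

In Section~\ref{sec:conseq} we deduce a subexponential bound for Thue--Mahler equations, and a subexponential time algorithm that lists all solutions over finite fields of polynomial size and large characteristic.

\subsection{An overview of the proof}

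For this overview, take $K=\F(X)$ and ignore logarithmic factors in the final counts. A solution of degree $h$ is determined by its zeros, its poles and one point where it equals $1$. Solutions of degree at most $h_0$ therefore number $s^{O(h_0)}$. We handle the others in two steps.
\begin{itemize}
\item \textbf{One differential equation for all large solutions.} We find a non-zero polynomial $P$ such that $P(u,u',\dots,u^{(d)})=0$ for every solution of degree above $h_0\approx s\,d^{-1/3}$.
\item \textbf{Counting on the differential equation.} A solution is essentially determined by $d+1$ initial values, and being a solution imposes polynomial conditions of degree $s^{O(1)}$ on these values. B\'ezout's theorem leaves $s^{O(d)}$ possibilities.
\end{itemize}
The two counts balance at $d=h_0=s^{3/4}$.

In \cite{GHKS25}, the received word includes the values of derivatives, and the lattice consists of polynomials that are linear in the derivatives. We are given no derivatives. The way around this is due to Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ26}, who used it to decode Reed--Solomon codes up to capacity; see also \cite{Jer26,HKS26}. One uses non-linear polynomials in the unknown derivatives and bounds their \emph{weight}, where the $j$-th derivative has weight $j$. The same grading underlies the jet differentials of Green and Griffiths \cite{GG80}.

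The decoding theorems do not apply directly, for three reasons. Our functions have poles. A solution may meet only $h+2$ distinct points of $S$, so its $3h$ agreements have to be counted with multiplicity. Finally, the rate $h/s$ is polynomially small, so $d$ must grow with $s$, and the exact dependence of $h_0$ on $d$ decides the exponent.

We write $u=A/B$ and use polynomials $Q$ in the derivatives of both $A$ and $B$. The three values $0,\infty,1$ then play symmetric roles, corresponding to the vanishing of $A$, $B$ and $A-B$. At each $\alpha\in S$, the local lattice consists of those $Q$ that vanish to order $\mu m$ whenever one of these three functions vanishes to order $\mu$. If $Q$ has degree $D$ in the derivatives, its value on a solution has degree about $Dh$ and has $3mh$ zeros. So it suffices to take $m$ slightly above $D/3$.

The main estimate is that the local lattice has a small determinant. We take $D\approx 2d\log d$ and choose the weight bound so that almost every monomial has degree at least about $d\log d$ in the derivatives of $A$. A zero of $A$ of order $\mu$ lowers the weight of such a monomial by $\mu d\log d$, while expanding to order $\mu m$ raises it by at most $\mu m\approx\frac23\mu d\log d$. Lowering the weight bound by $x$ shrinks the number of monomials by a factor $e^{x/d}$. The conditions for order $\mu$ therefore cost only a fraction $d^{-\mu/3}$ of the available dimension, and these costs can be summed over all $\mu$.

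\subsection*{Organization}
Section~\ref{sec:prelim} sets up notation and collects standard facts. Section~\ref{sec:equation} constructs the lattice and the differential equation. Section~\ref{sec:count} counts the solutions that satisfy the equation, proves Theorem~\ref{thm:main}, and gives the consequences and the lower bound.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Throughout, $\F$, $\gamma$ and $s$ satisfy the hypotheses of Theorem~\ref{thm:main}.
\begin{itemize}
\item Logarithms are natural, and implied constants are absolute unless indicated.
\item We put $\kappa=\gamma+1$, $\lambda=\log s$ and $\chi=2\gamma-2+s$. Note that $s-2\le\chi\le 3s-4$.
\item The degree of a function is the degree of its divisor of poles.
\item For a divisor $E$, the space $L(E)$ consists of $0$ and the functions $f$ with $\operatorname{div}f+E\ge0$. By Riemann--Roch, $\dim L(E)\ge\deg E+1-\gamma$, with equality if $\deg E\ge 2\gamma-1$.
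\item $\Omega(S)$ is the space of differentials with at most simple poles in $S$ and no other poles.
\end{itemize}

\subsection{The unit equation}

The second part of the next lemma is the Mason--Stothers theorem.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item If $\omega_1\ne\omega_2$ lie in $\Omega(S)$, then $\omega_2/(\omega_2-\omega_1)$ has degree at most $\chi$.
\item Every solution has degree at most $\chi$.
\item At most $s^{2h+2}$ solutions have degree at most $h$. In particular, $|\cU(S)|\le s^{6s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The elements of $\Omega(S)$ are the sections of a line bundle of degree $\chi$, which gives (1). For a solution $u$, the differentials $\omega_1=du/u$ and $\omega_2=du/(u-1)$ lie in $\Omega(S)$, and $u=\omega_2/(\omega_2-\omega_1)$. This gives (2).

A solution of degree $j$ has at most $s^j$ possible zero divisors and at most $s^j$ possible pole divisors. These determine it up to a scalar, and the scalar is fixed by a point of $S$ at which $u=1$. Summing $s^{2j+1}$ over $j\le h$ gives (3).
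\end{proof}

\subsection{Derivatives and lattices}

Fix a point $\infty\notin S$ of $\cC$, and let $\cO$ be the ring of functions that are regular away from $\infty$. The divisor $(2\gamma+1)\infty$ is very ample, so we can choose $X\in L((2\gamma+1)\infty)$ such that $dX$ vanishes at no point of $S$. Let $R$ be the divisor of zeros of $dX$. Since $dX$ has a pole of order at most $2\gamma+2$ at $\infty$ and no other pole, $\deg R\le4\gamma$. When $\gamma=0$ we have $\cO=\F[X]$ and $R=0$.

Write $\partial f=df/dX$. At any point $\alpha\ne\infty$ outside $R$, the function $T=X-X(\alpha)$ is a local parameter, and $\partial$ acts on expansions in $\F[[T]]$ as $d/dT$. At a point of multiplicity $r\ge1$ in $R$, applying $\partial$ lowers the order by at most $r+1\le 2r$. At $\infty$ it does not lower the order. Hence
\begin{equation}\label{eq:poles}
f\in L(k\infty)\quad\Longrightarrow\quad \partial^jf\in L(k\infty+2jR).
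\end{equation}
For a polynomial $P$ in $Y_0,\dots,Y_d$, we write $P[u]=P(u,\partial u,\dots,\partial^du)$. For a polynomial $Q$ in $A_0,\dots,A_d,B_0,\dots,B_d$, we write $Q[A,B]$ for the result of substituting $A_j=\partial^jA$ and $B_j=\partial^jB$.

A \emph{lattice} is an $\cO$-submodule $\cL\subseteq\cO^N$ whose \emph{colength} $\dim_\F\cO^N/\cL$ is finite. For $\cO=\F[X]$, the colength is the degree of the determinant of a basis, and the next lemma is the form of Minkowski's theorem used in \cite{GHKS24,GHKS25}.

\begin{lemma}[Minkowski's theorem]\label{lem:mink}
A lattice $\cL\subseteq\cO^N$ of colength $c$ contains a non-zero vector with all entries in $L(n\infty)$, where $n=\gamma+\lfloor c/N\rfloor$.
\end{lemma}

\begin{proof}
The space $L(n\infty)^N$ has dimension at least $N(n+1-\gamma)>c$, so its map to $\cO^N/\cL$ has a non-zero kernel.
\end{proof}

We also use the following standard form of B\'ezout's theorem.

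\begin{theorem}[see \cite{Hei83}]\label{thm:bezout}
The common zero set in $\F^r$ of any collection of polynomials of degree at most $\Delta$, where $\Delta\ge1$, has at most $\Delta^r$ isolated points.
\end{theorem}

\section{Construction of the differential equation}\label{sec:equation}

In this section we assume that $s$ exceeds a sufficiently large absolute constant $s_0$ and that $\kappa\le s/\lambda^8$. Set
\[
d=\lceil (s/\kappa)^{3/4}\rceil,\qquad D=\lceil 2d(\log d+2)\rceil,\qquad m=\lceil D/3\rceil+d.
\]
Then $\lambda^6\le d\le D<s$, and both $D$ and $m$ are $O(d\lambda)$. Our goal is the following theorem.

\begin{theorem}\label{thm:equation}
There are a number $h_0=O(\kappa^{1/4}s^{3/4}\lambda^2)$ and a non-zero $P\in\cO[Y_0,\dots,Y_d]$ of total degree at most $D$ such that $P[u]=0$ for every $u\in\cU(S)$ of degree greater than $h_0$.
\end{theorem}

Give the variables $A_j$ and $B_j$ weight $j$, for $0\le j\le d$. Let $N(w)$ be the number of monomials in these variables of degree exactly $D$ and weight at most $w$, so that $N(w)=0$ for $w<0$. We will choose an integer $W$ with $0\le W\le dD$. Let $\cV$ be the $\F$-span of the $N=N(W)$ monomials of degree $D$ and weight at most $W$. We identify $\cO\otimes\cV$ with $\cO^N$ by listing coefficients.

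For $\alpha\in S$, with local parameter $T=X-X(\alpha)$, let $\cL_\alpha$ be the set of $Q\in\cO\otimes\cV$ with the following property. For all $1\le\mu\le\chi$ and all $A,B\in\F[[T]]$,
\begin{equation}\label{eq:local}
T^\mu\text{ divides one of }A,\ B,\ A-B\quad\Longrightarrow\quad T^{\mu m}\text{ divides }Q[A,B].
\end{equation}
This set is an $\cO$-module. It plays the role of the single-point lattice of \cite{GHKS25}: it accounts for every option at $\alpha$ at once. Theorem~\ref{thm:equation} will follow from two propositions.

\begin{proposition}\label{prop:single}
For a suitable $W$, every $\cL_\alpha$ has colength $O(\lambda d^{-1/3}mN)$.
\end{proposition}

\begin{proposition}\label{prop:short}
For this $W$, the lattice $\cL_S=\bigcap_{\alpha\in S}\cL_\alpha$ contains a non-zero $Q$ whose coefficients lie in $L(n\infty)$, where $n=\gamma+O(s\lambda d^{-1/3}m)$.
\end{proposition}

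\subsection{Choice of the monomials}

Set
\[
\xi=e^{-1/d},\qquad y=\lceil10\lambda\rceil,\qquad D_0=\Big\lfloor d\log\frac{d}{2ey}\Big\rfloor,\qquad \rho=\xi^{D_0-m}.
\]
We have $m/d\le\frac23\log d+3$ and $D_0/d\ge\log\frac d{2ey}-1$. Therefore
\begin{equation}\label{eq:rho}
\rho\le 2e^5\,y\,d^{-1/3}=O(\lambda d^{-1/3}).
\end{equation}
Since $d\ge\lambda^6$ and $s>s_0$, it follows that $\rho\le1/2$, and in particular $D_0>m$.

Call a monomial \emph{light} if its total degree in $A_0,\dots,A_d$ is less than $D_0$, and \emph{heavy} otherwise. The proof of the next lemma uses the standard model of a random partition by independent geometric variables (see \cite{Fri93}).

\begin{lemma}\label{lem:weight}
There is an integer $W$ with $0\le W\le dD$ such that
\begin{enumerate}
\item $N(W-x)\le\xi^xN$ for every integer $x\ge0$;
\item the number $N_{\rm light}$ of light monomials in $\cV$ is at most $N/s^2$.
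\end{enumerate}
\end{lemma}

\begin{proof}
Choose $W$ to maximize $\xi^wN(w)$ over $0\le w\le dD$. Part (1) is then immediate.

Let $Z$ be the sum of $\xi^{\text{weight}}$ over all monomials of degree $D$, and let $Z_{\rm light}$ be the same sum over the light ones. Every such monomial has weight at most $dD$, so
\[
Z\le\sum_{w=0}^{dD}\xi^wN(w)\le(dD+1)\,\xi^WN .
\]
We also have $\xi^WN_{\rm light}\le Z_{\rm light}$. Thus $N_{\rm light}/N\le(dD+1)Z_{\rm light}/Z$.

Let $a_j,b_j$, for $1\le j\le d$, be independent random variables with
\[
\Pr[a_j=i]=\Pr[b_j=i]=(1-\xi^j)\,\xi^{ji}\qquad(i\ge0).
\]
Write $|a|=\sum_ja_j$, $|b|=\sum_jb_j$ and $Z_0=\prod_{j=1}^d(1-\xi^j)^{-2}$. Regard $a_j$ and $b_j$ as the exponents of $A_j$ and $B_j$. If $|a|+|b|\le D$, there are between $1$ and $D+1$ ways to complete the monomial to degree $D$ with the weight zero variables $A_0,B_0$. A light monomial has $|a|<D_0$. Hence
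\[
Z\ge Z_0\Pr\big[|a|+|b|\le D\big],\qquad Z_{\rm light}\le(D+1)Z_0\Pr\big[|a|<D_0\big].
\]

For the first probability, $\E a_j=1/(e^{j/d}-1)\le d/j$, so $\E(|a|+|b|)\le2d(\log d+1)$. Markov's inequality gives
\[
\Pr\big[|a|+|b|\le D\big]\ge\frac1{\log d+2}\ge\frac1D.
\]
For the second probability, we use the telescoping product
\[
\E\,\xi^{y|a|}=\prod_{j=1}^d\frac{1-\xi^j}{1-\xi^{j+y}}=\prod_{j=1}^y\frac{1-\xi^j}{1-\xi^{d+j}}\le\Big(\frac{2y}{d}\Big)^y .
\]
The last step holds because $1-\xi^j\le j/d$ and $1-\xi^{d+j}\ge1-1/e>1/2$. Since $\xi^{-D_0}\le d/(2ey)$, Markov's inequality now gives
\[
\Pr\big[|a|<D_0\big]\le\xi^{-yD_0}\Big(\frac{2y}d\Big)^y\le e^{-y}\le s^{-10}.
\]
Altogether, $N_{\rm light}/N\le(dD+1)(D+1)D\,s^{-10}\le s^{-2}$, as $d\le D<s$.
\end{proof}

\subsection{The lattice at a single point}

\begin{proof}[Proof of Proposition~\ref{prop:single}]
Take $W$ from Lemma~\ref{lem:weight}. The module $\cL_\alpha$ is the intersection of three modules, one for each of $A$, $B$ and $A-B$ in \eqref{eq:local}. The substitutions $(A_j,B_j)\mapsto(B_j,A_j)$ and $(A_j,B_j)\mapsto(A_j+B_j,B_j)$ preserve degree and weight, so they are automorphisms of $\cV$. They identify the second and third modules with the first. It is therefore enough to find $O(\lambda d^{-1/3}mN)$ homogeneous $\F$-linear conditions on $Q$ that imply \eqref{eq:local} when $T^\mu$ divides $A$.

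Expand the coefficients of $Q$ in $\F[[T]]$, and split $Q=Q_{\rm light}+Q_{\rm heavy}$ according to the type of the monomial.

\emph{Light monomials.} We require every coefficient of $Q_{\rm light}$ to be divisible by $T^{\chi m}$. This amounts to $\chi mN_{\rm light}\le3mN/s$ conditions. It makes $Q_{\rm light}[A,B]$ divisible by $T^{\mu m}$ for all $\mu\le\chi$.

\emph{Heavy monomials.} Fix $\mu$ and write $A=T^\mu U$ with $U\in\F[[T]]$. By the product rule, $\partial^jA$ is obtained by putting $U_i=\partial^iU$ in
\[
\sigma_\mu(A_j)=\sum_{i=\max(0,\,j-\mu)}^{j}\binom ji\frac{\mu!}{(\mu-j+i)!}\,T^{\mu-j+i}\,U_i .
\]
Let $\sigma_\mu$ also denote the substitution that replaces each $A_j$ in this way and fixes each $B_j$. Give $U_i$ weight $i$ and $T$ weight $-1$. Then $\sigma_\mu(A_j)$ is linear in the $U_i$ and homogeneous of weight $j-\mu$.

A heavy monomial of $\cV$ has weight at most $W$ and contains at least $D_0$ factors $A_j$. Every term of its image thus has weight at most $W-\mu D_0$, and multiplying by a power series in $T$ cannot increase this. Consequently, the coefficient of $T^l$ in $\sigma_\mu(Q_{\rm heavy})$ is a linear combination of monomials in $U_0,\dots,U_d,B_0,\dots,B_d$ of degree $D$ and weight at most $W-\mu D_0+l$.

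We require this coefficient to be the zero polynomial for each $l<\mu m$. Then $Q_{\rm heavy}[T^\mu U,B]$ is divisible by $T^{\mu m}$ for all $U,B\in\F[[T]]$. By Lemma~\ref{lem:weight}(1), the number of conditions is at most
\[
\mu m\cdot N\big(W-\mu(D_0-m)\big)\le\mu\rho^\mu\,mN .
\]
Since $\rho\le1/2$, we have $\sum_{\mu\ge1}\mu\rho^\mu\le4\rho$. The total number of conditions is at most $(4\rho+3/s)\,mN$, which is $O(\lambda d^{-1/3}mN)$ by \eqref{eq:rho}.
\end{proof}

\subsection{Combining the lattices}

In \cite{GHKS25}, triangular bases at different points are merged by Chinese remaindering, and their determinants multiply. We only need the effect on the determinant.

\begin{proof}[Proof of Proposition~\ref{prop:short}]
The natural map $\cO^N/\cL_S\to\bigoplus_{\alpha\in S}\cO^N/\cL_\alpha$ is injective. By Proposition~\ref{prop:single}, the colength of $\cL_S$ is therefore $O(s\lambda d^{-1/3}mN)$. Now apply Lemma~\ref{lem:mink}.
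\end{proof}

\subsection{Proof of Theorem~\ref{thm:equation}}

Let $Q$ and $n$ be as in Proposition~\ref{prop:short}, and set
\[
h_0=\frac{n+10\kappa dD}{3d}=O\big(s\lambda^2d^{-1/3}+\kappa d\lambda\big)=O\big(\kappa^{1/4}s^{3/4}\lambda^2\big).
\]
We first show that $Q$ vanishes on many representations of each large solution as a fraction.

\begin{lemma}\label{lem:vanish}
Let $u\in\cU(S)$ have degree $h>h_0$ and pole divisor $E_u$. Put $k=h+2\gamma+d$. Then $Q[uB,B]=0$ for every $B\in L(k\infty-E_u)$.
\end{lemma}

\begin{proof}
Put $A=uB$. Both $A$ and $B$ lie in $L(k\infty)$. By \eqref{eq:poles}, the function $Q[A,B]$ lies in $L((n+Dk)\infty+2WR)$. Since $W\le dD$ and $\deg R\le4\gamma$, its number of poles is at most
\[
n+Dk+8\gamma dD\le Dh+n+10\kappa dD=Dh+3dh_0 .
\]

The zeros of $u$, the poles of $u$ and the zeros of $u-1$ form three divisors of degree $h$ with disjoint supports in $S$. Suppose that $\alpha$ has multiplicity $\mu\ge1$ in one of them. Then $\mu\le h\le\chi$, and $T^\mu$ divides $A$, $B$ or $A-B$, respectively. As $Q\in\cL_\alpha$, the function $Q[A,B]$ vanishes to order at least $\mu m$ at $\alpha$. Its number of zeros is therefore at least
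\[
3mh\ge Dh+3dh>Dh+3dh_0 .
\]
A non-zero function has as many zeros as poles, so $Q[A,B]=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equation}]
It remains to eliminate $B$. Let $Q^*$ be obtained from $Q$ by the substitution
\[
A_j\mapsto\sum_{i=0}^j\binom jiY_iB_{j-i}.
\]
Over the field $K(B_0,\dots,B_d)$ this is a triangular linear change of variables with diagonal entries $B_0$. It is invertible, so $Q^*\ne0$. Expand
\[
Q^*=\sum_\nu P_\nu(Y_0,\dots,Y_d)\,B_0^{\nu_0}\cdots B_d^{\nu_d},
\]
and let $P$ be any non-zero $P_\nu$. It lies in $\cO[Y_0,\dots,Y_d]$, has total degree at most $D$, and does not depend on any particular solution.

Let $u$ be a solution of degree $h>h_0$. By Lemma~\ref{lem:vanish} and the product rule,
\begin{equation}\label{eq:allB}
\sum_\nu P_\nu[u]\cdot B^{\nu_0}(\partial B)^{\nu_1}\cdots(\partial^dB)^{\nu_d}=0\qquad\text{for all }B\in L(k\infty-E_u).
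\end{equation}
Take any point $x\neq\infty$ outside $S$ and $R$. The divisor $k\infty-E_u-(d+1)x$ has degree $2\gamma-1$. By Riemann--Roch, the first $d+1$ Taylor coefficients of $B\in L(k\infty-E_u)$ at $x$ can be prescribed arbitrarily. Since $d!\ne0$ in $\F$, so can the values $B(x),\dots,\partial^dB(x)$.

Evaluating \eqref{eq:allB} at $x$ thus gives a polynomial that vanishes on all of $\F^{d+1}$. Its coefficients $P_\nu[u](x)$ must all be zero. This holds for infinitely many $x$, so $P[u]=0$.
\end{proof}

\section{Counting the solutions}\label{sec:proof-count}\label{sec:count}

\subsection{Solutions that satisfy a differential equation}

\begin{theorem}\label{thm:count}
Let $s\ge3$ and $1\le d,D\le s$. If $P\in\cO[Y_0,\dots,Y_d]$ is non-zero of total degree at most $D$, then at most $s^{O(d)}$ elements $u\in\cU(S)$ satisfy $P[u]=0$.
\end{theorem}

The parametrization by initial values below is the one behind Kopparty's decoder for multiplicity codes \cite{Kop15}. Counting isolated points by B\'ezout's theorem is also used in \cite{Zan04,EZ08}, and degree bounds for varieties of solutions are used in \cite{Jer26}. The gain over \cite{Zan04,EZ08} is that we count in a space of dimension at most $d+1$, whereas their space has dimension equal to the rank.

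\begin{lemma}\label{lem:param}
Let $H\in\cO[Y_0,\dots,Y_r]$ have total degree at most $D$, and suppose that $J=\partial H/\partial Y_r$ is non-zero. Let $\beta\ne\infty$ be a point outside $R$. There are polynomials $\eta,\varphi_0,\varphi_1,\ldots\in\F[z_0,\dots,z_r]$ with
\[
\deg\eta\le D,\qquad\deg\varphi_j\le1+2jD,\qquad\varphi_j=z_j\eta^{2j}\ \text{ for }j\le r,
\]
and the following property. Suppose that $u\in K$ is regular at $\beta$, that $H[u]=0$, and that $J[u](\beta)\ne0$. Then the point $z(u)=(u(\beta),\dots,\partial^ru(\beta))$ satisfies $\eta(z(u))\ne0$ and
\[
\partial^ju(\beta)=\frac{\varphi_j(z(u))}{\eta(z(u))^{2j}}\qquad\text{for all }j\ge0.
\]
\end{lemma}

\begin{proof}
We work with polynomials in $Y_0,\dots,Y_r$ whose coefficients are regular at $\beta$, and let $\partial$ act on the coefficients. Define the derivations
\[
\delta_0=\partial+\sum_{j<r}Y_{j+1}\frac{\partial}{\partial Y_j},\qquad
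\delta_1=J\,\delta_0-(\delta_0H)\frac{\partial}{\partial Y_r},\qquad
\delta=J^{-1}\delta_1 .
\]
Differentiating $H[u]=0$ gives $\partial^{r+1}u=-(\delta_0H)[u]/J[u]$. It follows that $\partial(\Phi[u])=(\delta\Phi)[u]$ whenever $\Phi$ is a polynomial divided by a power of $J$. In particular, $\partial^ju=(\delta^jY_0)[u]$.

The derivation $\delta_1$ raises total degree by at most $D-1$, and
\[
\delta\big(\Phi/J^{2j}\big)=\big(J\,\delta_1\Phi-2j\,\Phi\,\delta_1J\big)/J^{2j+2}.
\]
By induction, $\delta^jY_0=\Phi_j/J^{2j}$ for a polynomial $\Phi_j$ of degree at most $1+2jD$. For $j\le r$ we have $\delta^jY_0=Y_j$. Let $\eta$ and $\varphi_j$ be obtained from $J$ and $\Phi_j$ by evaluating the coefficients at $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Put $P_0=P$. As long as $P_i$ involves some variable, let $P_{i+1}$ be its partial derivative with respect to the variable of highest index that it involves. The characteristic is zero or greater than $D$, so every $P_i$ is non-zero. After at most $D$ steps we reach a non-zero element of $\cO$. Hence each $u$ with $P[u]=0$ has an index $i<D$ with $P_i[u]=0$ and $P_{i+1}[u]\ne0$.

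Fix $i$, and let $\cU_i$ be the set of solutions with this property. Write $H=P_i$ and $J=P_{i+1}$, and let $Y_r$ be the variable of highest index in $H$. The set $\cU_i$ is finite by Lemma~\ref{lem:basic}. We can therefore choose a point $\beta\ne\infty$ outside $S$ and $R$ such that $\partial u(\beta)\ne0$ and $J[u](\beta)\ne0$ for all $u\in\cU_i$.

Put $T=X-X(\beta)$ and $M=3\chi+2$, so that $r<M<9s$. With the polynomials of Lemma~\ref{lem:param}, define
\[
U_z(T)=\sum_{j=0}^M\frac{\varphi_j(z)}{j!\,\eta(z)^{2j}}\,T^j\qquad\text{whenever }\eta(z)\ne0 .
\]
Let $\cZ$ be the set of $z\in\F^{r+1}$ that satisfy the following two conditions.
\begin{enumerate}
\item[(a)] $\eta(z)\ne0$, $U_z(0)\notin\{0,1\}$ and $U_z'(0)\ne0$.
\item[(b)] There are $\omega_1=f_1\,dT$ and $\omega_2=f_2\,dT$ in $\Omega(S)$ such that, modulo $T^M$,
\[
U_z'/U_z\equiv f_1\qquad\text{and}\qquad U_z'/(U_z-1)\equiv f_2 .
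\]
\end{enumerate}

\emph{The set $\cU_i$ injects into $\cZ$.} For $u\in\cU_i$ we have $U_{z(u)}\equiv u\pmod{T^{M+1}}$. Thus $z(u)\in\cZ$, with $\omega_1=du/u$ and $\omega_2=du/(u-1)$. The difference of two distinct solutions has degree at most $2\chi$, so it cannot vanish to order $M+1$ at $\beta$. Hence $u\mapsto z(u)$ is injective.

\emph{The set $\cZ$ is finite.} Let $z\in\cZ$. By (a) and (b), $f_1(0)\ne f_2(0)$. The function $v=\omega_2/(\omega_2-\omega_1)$ is therefore regular at $\beta$, and $v\equiv U_z\pmod{T^M}$. In particular, $dv\ne0$. By Lemma~\ref{lem:basic}(1), $v$ has degree at most $\chi$.

The differential $dv-v\omega_1$ has at most $2\chi+s$ poles. If it were non-zero, it would have at most $2\chi+s+2\gamma-2=3\chi$ zeros. But it vanishes to order at least $M-1=3\chi+1$ at $\beta$. So $dv/v=\omega_1$, and in the same way $dv/(v-1)=\omega_2$.

At a point $x\notin S$, the differential $dv/v$ is regular, so its residue $\ord_xv$ is zero in $\F$. Since $|\ord_xv|\le\chi<9s$, we get $\ord_xv=0$. The same applies to $v-1$, and hence $v\in\cU(S)$. Finally, $z_j=\partial^jv(\beta)$ for $j\le r$, so $v$ determines $z$. As $\cU(S)$ is finite, so is $\cZ$.

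\emph{The set $\cZ$ is cut out by equations of low degree.} Condition (a) defines a Zariski open set. Condition (b) says that two elements of $\F[T]/(T^M)$ lie in a fixed linear subspace, namely the image of $\Omega(S)$. For any power series $V$ with $V(0)\ne0$,
\[
V(0)^M\cdot\frac{V'}{V}\equiv V'\sum_{j=0}^{M-1}\big(V(0)-V\big)^jV(0)^{M-1-j}\pmod{T^M},
\]
and the right side is homogeneous of degree $M$ in the coefficients of $V$. Apply this to $V=\eta^{2M}U_z$ and $V=\eta^{2M}(U_z-1)$, whose coefficients are polynomials in $z$ of degree at most $1+2MD$. On the open set (a), condition (b) is then equivalent to the vanishing of polynomials of degree at most $\Delta=3M^2D$.

Since $\cZ$ is finite, its points are isolated in the zero set of these polynomials. Theorem~\ref{thm:bezout} gives $|\cU_i|\le|\cZ|\le\Delta^{d+1}$. Summing over $i$ gives the bound $D\Delta^{d+1}=s^{O(d)}$.
\end{proof}

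\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have to show that $\log|\cU(S)|=O(\kappa^{1/4}s^{3/4}\lambda^3)$. Lemma~\ref{lem:basic} gives $\log|\cU(S)|\le6s\lambda$. This suffices if $s\le s_0$. It also suffices if $\kappa>s/\lambda^8$, because then $\kappa^{1/4}s^{3/4}\lambda^3>s\lambda$.

Otherwise, take $h_0$ and $P$ from Theorem~\ref{thm:equation}. By Lemma~\ref{lem:basic}, at most $s^{2h_0+2}$ solutions have degree at most $h_0$. All other solutions satisfy $P[u]=0$, and there are at most $s^{O(d)}$ of these by Theorem~\ref{thm:count}. Since $h_0=O(\kappa^{1/4}s^{3/4}\lambda^2)$ and $d=O(s^{3/4})$, the theorem follows.
\end{proof}

\subsection{Consequences and a lower bound}\label{sec:conseq}

The classical reduction of Thue--Mahler equations to unit equations gives the following. An \emph{$S$-integer} is a function with no poles outside $S$.

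\begin{corollary}
Let $K$ have characteristic zero, and let $\Phi\in K[x,y]$ be a binary form with three pairwise non-proportional linear factors $\ell_1,\ell_2,\ell_3$ over $\overline K$. Consider the pairs of $S$-integers $(x,y)$ for which $\Phi(x,y)$ is an $S$-unit and the cross-ratio of $(x:y)$ with the roots of $\ell_1,\ell_2,\ell_3$ is non-constant. These pairs give at most $\exp(O_{K,\Phi}(s^{3/4}\log^3s))$ distinct ratios $(x:y)$.
\end{corollary}

\begin{proof}
Over a splitting field $K'$, write $\Phi$ as a product of linear forms that include $\ell_1,\ell_2,\ell_3$, and write $\ell_3=c_1\ell_1+c_2\ell_2$. Let $S'$ consist of the points above $S$ together with a fixed finite set. Choose this set larger than the genus of $K'$, and so that $c_1,c_2$ are $S'$-units and all the linear forms have $S'$-integral coefficients. Then $|S'|=O_{K,\Phi}(s)$.

The values of the linear forms at $(x,y)$ are $S'$-integers whose product is an $S'$-unit, so each of them is an $S'$-unit. The cross-ratio $u=c_1\ell_1(x,y)/\ell_3(x,y)$ therefore lies in $\cU(S')$, and it determines $(x:y)$. Apply Theorem~\ref{thm:main} to $S'$.
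\end{proof}

The proof of the main theorem is also algorithmic.

\begin{corollary}
Let $\F_q$ have characteristic greater than $9s$, and let $S\subseteq\F_q$ have size $s$. All solutions in $\overline{\F}_q(X)$ can be listed deterministically in time $\exp(O(s^{3/4}(\log^3s+\log q)))$.
\end{corollary}

\begin{proof}
We may assume that $s$ is large. The proof of Lemma~\ref{lem:basic}(3) shows that all solutions lie in $\F_q(X)$, and it enumerates those of degree at most $h_0$ within the time bound.

For each $W\le dD$, the conditions in the proof of Proposition~\ref{prop:single} form a linear system over $\F_q$ of size $s^{O(d)}$ in the coefficients of a polynomial $Q$ of $X$-degree at most $n$. For some $W$ this system has a non-zero solution, and any such solution yields a polynomial $P$ as in Theorem~\ref{thm:equation}.

Let $u$ be a remaining solution, and let $i$ be its index in the proof of Theorem~\ref{thm:count}. The non-zero function $P_{i+1}[u]$ has degree $s^{O(1)}$. A fixed extension of $\F_q$ of size at most $q\,s^{O(1)}$ therefore contains a point $\beta\notin S$ where it does not vanish. Try all $i$, all $\beta$ and all initial values $z$ in this extension, which is $(qs)^{O(d)}$ choices. For each choice, compute $U_z$, reconstruct a rational function of degree at most $\chi$ from it by Pad\'e approximation, and test whether that function is a solution.
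\end{proof}

Finally, a pigeonhole argument in the manner of \cite{EST88} shows that no polynomial bound holds under the hypotheses of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:lower}
Let $s\ge324$, let $p$ be a prime with $9s<p\le18s$, and put $h=\lfloor\sqrt s/18\rfloor$. There is a set $S$ of $s$ points of the projective line over $\overline{\F}_p$ with $|\cU(S)|\ge2^{h-1}$.
\end{proposition}

\begin{proof}
Fix $\Sigma\subseteq\F_p$ of size $\lfloor s/2\rfloor$. The number $t$ of monic polynomials with $h$ distinct roots, all in $\Sigma$, is at least $(s/3h)^h$. The difference of two distinct such polynomials is one of fewer than $p^h$ non-zero polynomials of degree less than $h$. So the number of ordered pairs $(A,\tilde A)$ with some fixed difference $E=A-\tilde A\neq0$ is at least
\[
\frac{t(t-1)}{p^h}\ge\frac12\Big(\frac{s^2}{9h^2p}\Big)^h\ge2^{h-1}.
\]
Let $S$ be any set of size $s$ that contains $\Sigma$, the roots of $E$ and the point at infinity. For each such pair, $u=A/E$ and $1-u=-\tilde A/E$ are $S$-units. The function $u$ has a pole at infinity of order between $1$ and $h<p$, so $du\ne0$. Distinct pairs give distinct functions $u$.
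\end{proof}

\end{document}
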